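# Optimality of Nested Dissection for Path Problems in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nested dissection solves single-source path problems on an $n$-vertex planar graph with $O(n^{3/2})$ semiring operations. For algorithms that use only semiring operations, this bound of Lipton, Rose and Tarjan has stood since 1979. It was known to be optimal among vertex elimination orders, which leaves open whether some other arrangement of the operations does better.

We show that none does. Every $(\min,+)$ circuit that computes the distance from a corner to the center of the $m\times m$ grid, for all real arc weights without negative cycles, has $\Omega(m^3)$ gates. The $(\min,+)$ complexity of planar shortest paths with real weights is therefore $\Theta(n^{3/2})$. The same lower bound holds for Tarjan's path expressions.

We also prove a bound for individual graphs. On every connected graph excluding a fixed minor, nested dissection uses $O((n+S)\log^3 n)$ operations, where $S$ is the size of the smallest single-source circuit for that graph.

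## 1 Introduction

### 1.1 Path problems and vertex elimination

Many path algorithms perform a sequence of operations that depends on the graph but not on its weights. A typical step is

$$d[u,w]\leftarrow\min\{d[u,w],\ d[u,v]+d[v,w]\}.\tag{1}$$

In the Bellman–Ford algorithm, $u$ is the source and $vw$ is an arc. In vertex elimination, one performs (1) for all pairs of current neighbors $u,w$ of $v$ and then deletes $v$.

Replacing $(\min,+)$ by the operations of another semiring, with a star operation for cycles, turns elimination into an algorithm for bottleneck paths, linear systems or regular expressions [17, 24]. The same fixed sequence of operations can be reused when the weights change. This is exploited in route planning [5] and in recent semiring solvers [23].

The cost of elimination depends on the vertex order. *Nested dissection* finds a small separator, treats the remaining components recursively, and eliminates the separator last. On planar graphs it uses $O(n^{3/2})$ operations [8, 18].

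Planar shortest paths with real weights can be computed in nearly linear time [7, 21]. Those algorithms branch on comparisons, so they do not transfer to other semirings. This raises two questions. Can an algorithm that uses only semiring operations beat $n^{3/2}$ on planar graphs? And is there any planar graph on which such an algorithm is much faster than nested dissection?

We study both questions for $(\min,+)$ circuits, the standard model of pure dynamic programming [13, 14]. A circuit may take the minimum or the sum of any two earlier values. These values need not be lengths of paths.

### 1.2 Previous Results

George [8] and Hoffman, Martin and Rose [11] proved that every elimination order on the $m\times m$ grid costs $\Omega(m^3)$ operations. Their arguments use the cliques that elimination creates, and do not apply to general circuits.

Straight-line computations over semirings were studied by Jerrum and Snir [13] and, for path problems, by Mahr [20]. All-pairs distances in the complete graph need cubic size, and Jukna [14] asks whether a single distance does. We know of no published circuit lower bound for a single distance, in any family of graphs, that is superlinear in the number of arcs. For NP-hard problems there are exponential lower bounds in terms of width parameters [15, 16]. In particular, Korhonen [16] bounds the circuit size for maximum weight independent set on every minor-free graph in terms of its treewidth.

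More is known for algorithms that only relax arcs. Eppstein [6] and Hu and Kozma [12] prove cubic lower bounds on complete graphs, and Atalig et al. [1] allow some adaptivity. Eppstein [6] and Frisk et al. [3] also treat sparser graphs, the latter over stable semirings. The non-adaptive bounds use the fact that the relaxation schedule must contain every simple path as a subsequence, and we borrow this viewpoint. The bounds themselves say nothing about nested dissection, which creates shortcuts that are not arcs of the graph.

### 1.3 Our Contributions

Let $\Gamma_m$ be the grid on $\{0,\dots,m-1\}^2$. Its *corner* is $(0,0)$ and its *center* is $(\lfloor m/2\rfloor,\lfloor m/2\rfloor)$. Each edge of a graph stands for two opposite arcs with separate weights. A real weighting is *conservative* if no directed cycle has negative weight.

Our **first contribution** is a tight lower bound for a single distance.

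**Theorem 1.** *Every $(\min,+)$ circuit that computes the distance from the corner to the center of $\Gamma_m$ for all conservative weightings has $\Omega(m^3)$ addition gates.*

Together with [18], this shows that the worst-case complexity on $n$-vertex planar graphs is $\Theta(n^{3/2})$, for one target or for all targets.

Our **second contribution** is the corresponding bound for the generic path problem. A *path expression program* is a straight-line program over union, concatenation and Kleene star whose output denotes the set of all walks between two given vertices. Tarjan [24] showed that a wide range of path problems can be solved by evaluating such expressions.

**Corollary 2.** *Every path expression program for the corner and center of $\Gamma_m$ has $\Omega(m^3)$ concatenations.*

Our **third contribution** compares nested dissection with the best circuit for each graph.

**Theorem 3.** *Fix a graph $H$. Let $G$ be a connected $H$-minor-free graph on $n$ vertices, and let $s$ be a vertex. Suppose that a $(\min,+)$ circuit of size $S$ computes all distances from $s$ for all conservative weightings. Then nested dissection, as defined in Section 6, gives such a circuit of size $O((n+S)\log^3 n)$.*

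Negative weights are essential to our proofs for general circuits. We do not settle the case of circuits that need only be correct on nonnegative weights. For algorithms built from steps (1), our lower bound already holds with weights in $\{0,1\}$ (Theorem 7).

### 1.4 Paper Organization

Section 2 defines the models. Section 3 converts circuits into sequences of steps (1). Section 4 proves the lower bound for such sequences, and Section 5 derives Theorem 1 and Corollary 2. Section 6 proves Theorem 3. Two routine proofs are in the appendices.

## 2 Preliminaries

### 2.1 Circuits

A *circuit* for a graph $G$ is a directed acyclic graph whose sources are arc variables $x_e$ or real constants. Every other node is a gate that takes the minimum or the sum of two inputs. The *size* is the number of gates. Each output computes a distance $\operatorname{dist}(s,t)$ for all conservative weightings. We assume that every node has a path to an output.

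Each node $g$ *produces* a finite set $M_g$ of nonnegative integer vectors indexed by arcs. A constant produces $\{0\}$, and $x_e$ produces the unit vector of $e$. A minimum gate produces the union of the sets of its inputs. An addition gate produces all sums of one vector from each input.

The *boundary* $\partial\mu$ of a vector $\mu$ assigns to each vertex its inflow minus its outflow. We write $\mathbf 1_P$ and $\mathbf 1_v$ for the indicator vectors of a path and a vertex.

**Lemma 4.** *If an output $o$ computes $\operatorname{dist}(s,t)$, then $\mathbf 1_P\in M_o$ for every simple $s$–$t$ path $P$. For every node $g$, all vectors in $M_g$ have the same boundary.*

The proof is in Appendix A. Denote the common boundary by $\partial g$. For an addition gate $g$ with inputs $g_1,g_2$, let

$$B_g=\operatorname{supp}(\partial g_1)\cup\operatorname{supp}(\partial g_2).$$

### 2.2 Triple Programs

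A *triple program* of length $T$ is a sequence of $T$ triples $(u,v,w)$ of distinct vertices. Positions in the sequence are called *times*. To run the program, initialize $d$ with the arc weights, and with $\infty$ on all other pairs. Then perform (1) for each triple in order.

A *parse tree* of a simple path $P$ is a binary tree of subpaths, with root $P$ and single edges as leaves. An internal node runs from a vertex $u$ to a vertex $w$ and is split into its children at a vertex $v$. It is labeled with a time at which the program has the triple $(u,v,w)$. These times strictly increase toward the root.

The program *parses* $P$ if such a tree exists. It is *complete* for $(s,t)$ if it parses every simple $s$–$t$ path.

A program that computes $\operatorname{dist}(s,t)$ for all weights in $\{0,1\}$ is complete. Indeed, give weight $0$ exactly to the arcs of $P$. By induction on time, $d[u,w]=0$ only if $P$ has a parsed subpath from $u$ to $w$.

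### 2.3 Minor Models

A *model* of $G'$ in $G$ is a surjection $\pi:U\to V(G')$, with $U\subseteq V(G)$, such that:

- each fiber $\pi^{-1}(v)$ induces a connected subgraph;
- the fibers of adjacent vertices are joined by an edge.

We call $U$ the *domain*. A composition of models is a model.

## 3 From Circuits to Triple Programs

A gate can assemble many disjoint parts of a path at once, whereas a triple joins only two. We first simulate a gate $g$ by at most $|B_g|^3$ triples. We then pass to a random minor in which gates with large $B_g$ rarely survive.

**Lemma 5 (Simulation).** *Suppose a circuit for $G$ has an output $\operatorname{dist}(s,t)$. Let $\pi:U\to V(G')$ be a model with $s,t\in U$ and $\pi(s)\neq\pi(t)$. Then $G'$ has a triple program that is complete for $(\pi(s),\pi(t))$ and has length at most*

$$\sum_{g:\ B_g\subseteq U,\ |\pi(B_g)|\ge3}|\pi(B_g)|^3 .$$

*Proof.* Consider the addition gates with $B_g\subseteq U$ in topological order. Each contributes one block of triples. The block has a round for each $v\in\pi(B_g)$, which lists all triples $(u,v,w)$ of distinct vertices of $\pi(B_g)$.

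This is the Floyd–Warshall order, and it has the following property. Suppose a simple path is a concatenation of subpaths parsed before the block, and all their endpoints lie in $\pi(B_g)$. Then the path is parsed by the end of the block. To see this, split it at the junction whose round comes last, and use induction on the rounds.

Fix a simple path $P$ from $\pi(s)$ to $\pi(t)$. Lift it to a simple $s$–$t$ path $\hat P$ that traverses the corresponding fibers in order. Each arc of $P$ lifts to one arc of $\hat P$ between two fibers. For $\mu\le\mathbf 1_{\hat P}$, let $\bar\mu$ indicate the arcs of $P$ whose lifts occur in $\mu$. Call the maximal subpaths formed by these arcs the *runs* of $\mu$.

Arcs inside a fiber cancel, so

$$\partial\bar\mu(v)=\sum_{u\in\pi^{-1}(v)}\partial\mu(u).$$

Hence every endpoint of a run lies in $\pi(\operatorname{supp}\partial\mu)$.

We claim that if $\mu\in M_g$ and $\mu\le\mathbf 1_{\hat P}$, then the blocks of the gates up to $g$ parse all runs of $\mu$. This is immediate for sources, and minimum gates inherit it from their inputs.

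At an addition gate, write $\mu=\mu_1+\mu_2$ with $\mu_i\in M_{g_i}$. Both summands are at most $\mathbf 1_{\hat P}$, so $B_g\subseteq V(\hat P)\subseteq U$. Each run of $\mu$ is a concatenation of runs of $\mu_1$ and $\mu_2$. These are already parsed and have their endpoints in $\pi(B_g)$. The block property proves the claim.

By Lemma 4, the output produces $\mathbf 1_{\hat P}$, whose only run is $P$. ∎

The next construction plays the role of the random restrictions that remove wide clauses in proof complexity [2]. Let $m'=\lfloor m/4\rfloor$. For $0\le i,j<m'$, the *cell* $(i,j)$ of $\Gamma_m$ consists of the vertices $(4i+p,4j+q)$ with $0\le p,q\le3$.

**Lemma 6 (Random Model).** *For $m\ge8$ there is a random model of $\Gamma_{m'}$ in $\Gamma_m$ with the following properties.*

1. *The fiber of $(i,j)$ is contained in cell $(i,j)$.*
2. *The corner and center of $\Gamma_m$ are always in the domain.*
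3. *A fixed set that meets $r$ cells is contained in the domain with probability at most $(7/9)^{(r-2)/4}$.*

*Proof.* Choose independent uniform $\varepsilon_{i,j}\in\{0,1,2\}$ for $0\le i,j\le m'$. In the local coordinates $(p,q)$, the fiber of $(i,j)$ consists of:

- the vertices with $p,q\le2$ and $\varepsilon_{i,j}\in\{p,q\}$;
- the vertices $(3,q)$ with $q$ between $\varepsilon_{i,j}$ and $\varepsilon_{i+1,j}$, inclusive;
- the vertices $(p,3)$ with $p$ between $\varepsilon_{i,j}$ and $\varepsilon_{i,j+1}$, inclusive.

This is a cross with two connecting segments. It is connected, and it is adjacent to the crosses in cells $(i+1,j)$ and $(i,j+1)$. In the two cells containing the corner and the center, enlarge the fiber to the whole cell.

A vertex of any other cell $(i,j)$ is in the domain with probability at most $7/9$. This event depends only on $\varepsilon_{i,j}$, $\varepsilon_{i+1,j}$ and $\varepsilon_{i,j+1}$. Among $r$ cells, at least $(r-2)/4$ are not enlarged and have the same value of $(i\bmod2,\ j\bmod2)$. Choosing one vertex of the set in each of these cells gives independent events. ∎

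## 4 Lower Bound for Triple Programs

Let $C_k$ be the cylindrical grid on $\mathbb Z_{96k}\times\{0,\dots,4k+1\}$, with terminals $s=(0,0)$ and $t=(0,4k+1)$. Throughout this section, $\ell=4k$ and $K=3312$.

**Theorem 7.** *Every triple program that is complete for $(s,t)$ in $C_k$ has length at least $k^3/(7K)$.*

We first explain the plan. A spiral in $C_k$ can make $\Theta(k)$ turns, and we would like to charge $\Omega(k^2)$ steps to each. However, a program need not follow the spiral from one end. It can start at many places along it and join the resulting subpaths later.

We show that a short program can start in this way on only a small fraction of the possible turns. A spiral that avoids those turns must be parsed from its two ends. This leaves a problem about subsequences.

### 4.1 Spirals

Our alphabet has letters $a_1,\dots,a_k$ and $b_1,\dots,b_k$. A *word* is a nonempty sequence in which $a$-letters and $b$-letters alternate, and the indices within each type strictly increase. For example, $a_2b_1a_3b_7$ is a word.

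Choose independent uniform *offsets* $\theta_0,\dots,\theta_{23}\in\{1,\dots,k\}$. They are shared by all words.

A word $\omega=z_1\cdots z_r$ defines a piecewise linear function $F$. Put $c_0=0$ if $z_1$ is an $a$-letter, and $c_0=12$ otherwise. The letter $z_p$ owns the twelve integers $c$ with $c_0+12(p-1)\le c<c_0+12p$. For these, set

$$F(c\ell)=3\cdot\operatorname{index}(z_p)+\theta_{c\bmod24}.$$

Call the points $c\ell$ *breakpoints*, and interpolate linearly between consecutive ones. Let $[X_0,X_1]$ be the resulting domain.

The values of $F$ lie in $[4,4k]$, so its slopes have absolute value less than $1$. Since the indices increase,

$$F(X+24\ell)\ge F(X)+3\tag{2}$$

whenever both sides are defined.

For each integer $X$ with $X_0\le X<X_1$, take the horizontal edge from $(X,\lfloor F(X)\rfloor)$ to $(X+1,\lfloor F(X)\rfloor)$. Here the *abscissa* $X$ is read modulo $24\ell=96k$. Join consecutive horizontal edges by a vertical edge when their heights differ. Call the resulting walk $Q(\omega)$.

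A vertex visited at abscissa $X$ has height $y$ with

$$F(X)-2<y<F(X)+1.\tag{3}$$

By (2) and (3), later turns are strictly higher in every column. Thus $Q(\omega)$ is a simple path. If $\omega'$ is a contiguous part of $\omega$, then $Q(\omega')$ is a subpath of $Q(\omega)$.

We extend $Q(\omega)$ to a simple $s$–$t$ path $P(\omega)$. From $s$, follow row $0$ to the column of the first vertex of $Q(\omega)$, and go up to that vertex. From the last vertex of $Q(\omega)$, go up to row $4k+1$ and follow that row to $t$. At least one edge is added at each end.

The *span* of a subpath of $Q(\omega)$ is its number of horizontal edges. For a word with one or two letters, $Q(\omega)$ has span $11\ell$ or $23\ell$. In these cases each column corresponds to at most one abscissa, and this correspondence does not depend on the offsets.

**Lemma 8.** *Fix a word $\omega$ with at most two letters, and vertices $u,v$ whose abscissae differ by $d\ge1$. Then*

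$$\Pr[u,v\in Q(\omega)]\le\frac{K}{kd}.$$

*If the abscissa of a third vertex $w$ differs from both by at least $2\ell$, then*

$$\Pr[u,v,w\in Q(\omega)]\le\frac{6K}{k^2d}.$$

The proof is a direct calculation, given in Appendix B.

### 4.2 Compressible Words

For the rest of this section, fix a complete program of length $T$. A two-letter word $\omega$ is *compressible* if the program parses some subpath of $Q(\omega)$ of span greater than $5\ell$.

**Lemma 9.** *Each two-letter word is compressible with probability at most $3KT/(2k^3)$.*

*Proof.* Fix the word $\omega$. We assign a *gain* to each triple $(u,v,w)$. Suppose its vertices have abscissae $X_u\le X_v\le X_w$ in $[X_0,X_1]$, and the larger of $X_v-X_u$ and $X_w-X_v$ is at least $2\ell$. Then its gain is the smaller of these two differences. Every other triple has gain $0$. Gains do not depend on the offsets.

Let $Z$ be the sum, over all times, of the gains of the triples whose three vertices lie on $Q(\omega)$. Lemma 8 gives $\mathbb E Z\le6KT/k^2$.

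Suppose $\omega$ is compressible, and take a parse tree of a subpath of span greater than $5\ell$. Starting at the root, move to a child of largest span until the span drops below $4\ell$. At each move, that child has span at least $2\ell$. The span therefore decreases by exactly the gain of the node's triple.

These nodes have distinct times, so $Z>\ell=4k$. Markov's inequality finishes the proof. ∎

Call a pair $(i,j)$ *good* if neither $a_ib_j$ nor $b_ja_i$ is compressible. The set $\mathcal G$ of good pairs satisfies

$$\mathbb E|\mathcal G|\ge k^2-\frac{3KT}{k}.\tag{4}$$

A word is *admissible* if it has at least two letters and every two consecutive letters form a good pair.

**Lemma 10.** *If $\omega$ is admissible, then every parsed subpath of $Q(\omega)$ has span at most $5\ell$.*

*Proof.* Suppose not. By descending to children of largest span, we find a parsed subpath $J$ with span in $(5\ell,10\ell]$.

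Write $\omega=z_1\cdots z_r$. Let $z_p$ be the last letter whose path begins at or before the first vertex of $J$. If $p=r$, then $J\subseteq Q(z_{r-1}z_r)$. Otherwise $J$ cannot contain all of $Q(z_{p+1})$, which has span $11\ell$, and so $J\subseteq Q(z_pz_{p+1})$. In either case two consecutive letters form a compressible word, a contradiction. ∎

### 4.3 The Trace of a Program

We next summarize the program by a string of letters. The *load* of a triple $(u,v,w)$ on a letter $z$ is a sum over the two pairs $\{u,v\}$ and $\{v,w\}$. A pair contributes the distance between its abscissae if both its vertices lie on $Q(z)$, and $0$ otherwise.

Let $L_z(\tau)$ be the total load on $z$ of the first $\tau$ triples. The letter $z$ is *emitted* at time $\tau$ if

$$\left\lfloor\frac{L_z(\tau)}{2k}\right\rfloor>\left\lfloor\frac{L_z(\tau-1)}{2k}\right\rfloor .$$

The *trace* $\sigma$ lists the emitted letters in time order, with ties broken arbitrarily.

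By Lemma 8, each triple has expected load at most $2K/k$ on each letter. There are $2k$ letters, and $z$ is emitted at most $L_z(T)/(2k)$ times. Hence

$$\mathbb E|\sigma|\le\frac{2KT}{k}.\tag{5}$$

Let $\sigma^{\mathrm R}$ be the reversal of $\sigma$.

**Lemma 11.** *For every choice of offsets, every admissible word is a subsequence of $\sigma\sigma^{\mathrm R}$.*

*Proof.* Let $\omega$ be admissible, and fix a parse tree of $P(\omega)$. Call the maximal nodes contained in $Q(\omega)$ *pieces*. They partition the edges of $Q(\omega)$, and each has span at most $5\ell$ by Lemma 10.

The *stamp* of a piece is the time of its parent. A piece is *forward* if its sibling precedes it on the path, and *backward* otherwise.

Let $I$ be a forward piece with sibling $I'$. Their parent is not contained in $Q(\omega)$, so $I'$ begins before $Q(\omega)$ does. Every piece before $I$ is therefore a proper descendant of $I'$. The parent of such a piece lies within $I'$, so it can leave $Q(\omega)$ only at the beginning.

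It follows that every piece before a forward piece is forward and has a smaller stamp. Symmetrically, every piece after a backward piece is backward and has a smaller stamp. Along $Q(\omega)$ we thus see forward pieces with increasing stamps, followed by backward pieces with decreasing stamps.

Consider a letter $z$ of $\omega$. At most two pieces share an edge with $Q(z)$ without being contained in it. The pieces inside $Q(z)$ therefore have total span at least $11\ell-10\ell=4k$.

If the forward pieces among them have total span at least $2k$, assign those pieces to $z$ and call $z$ forward. Otherwise assign the backward ones, which have total span at least $2k$. The forward letters form a prefix of $\omega$.

Each piece assigned to $z$ contributes its span to $L_z$ at the time of its stamp. So $z$ is emitted at some time between the smallest and largest stamps of its assigned pieces, inclusive. These time intervals are disjoint and increasing along the forward prefix. They are disjoint and decreasing along the remaining suffix. The prefix is therefore a subsequence of $\sigma$, and the suffix is a subsequence of $\sigma^{\mathrm R}$. ∎

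### 4.4 Supersequences of Admissible Words

The last ingredient holds for an arbitrary set $\mathcal G$ of pairs. Its proof is modeled on the labeling argument of Graham and Kleitman for increasing trails [10].

**Lemma 12.** *If a string $\rho$ contains every admissible word as a subsequence, then $|\rho|\ge|\mathcal G|$.*

*Proof.* For a nonempty subsequence $\omega$ of $\rho$, let $e(\omega)$ be the length of the shortest prefix of $\rho$ containing it. Position $e(\omega)$ of $\rho$ holds the last letter of $\omega$.

Every letter $z$ that belongs to a good pair occurs in $\rho$. For each such letter we maintain a word $\omega_z$ ending in $z$, initially the single letter $z$.

Process the good pairs in lexicographic order. At the pair $(i,j)$, the positions $e(\omega_{a_i})$ and $e(\omega_{b_j})$ differ, since they hold different letters.

- If $e(\omega_{a_i})>e(\omega_{b_j})$, replace $\omega_{b_j}$ by $\omega_{a_i}b_j$.
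- Otherwise, replace $\omega_{a_i}$ by $\omega_{b_j}a_i$.

By induction, the new word is admissible and uses only processed pairs. Indeed, if $\omega_{a_i}$ ends in $b_{j'}a_i$, then $(i,j')$ was processed earlier, so $j'<j$. Likewise, if $\omega_{b_j}$ ends in $a_{i'}b_j$, then $i'<i$.

Each step moves $e(\omega_z)$, for one letter $z$, to a strictly later occurrence of $z$. Different steps therefore reach different positions of $\rho$. ∎

*Proof of Theorem 7.* Lemmas 11 and 12 give $2|\sigma|\ge|\mathcal G|$ for every choice of offsets. Taking expectations and using (4) and (5),

$$\frac{4KT}{k}\ge k^2-\frac{3KT}{k}.$$

Thus $T\ge k^3/(7K)$. ∎

## 5 Lower Bounds for the Grid

We now combine Sections 3 and 4. We also keep track of which gates are counted, since Section 6 needs this information.

**Proposition 13.** *Suppose a circuit for $G$ has an output $\operatorname{dist}(s,t)$. Let $\pi:U\to V(\Gamma_m)$ be a model, with $m\ge500$, that maps $s$ to the corner and $t$ to the center. Then $\Omega(m^3)$ addition gates $g$ satisfy $B_g\subseteq U$ and $|\pi(B_g)|\ge3$.*

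*Proof.* Put $k=\lfloor m/500\rfloor$, $m'=\lfloor m/4\rfloor$ and $\eta=4k+2$. Then $m'\ge125k\ge96k+2\eta$.

We first give a model of $C_k$ in $\Gamma_{m'}$. For $0\le y<\eta$, the vertices at distance $y$ from the outer boundary form a cycle. For $0\le X<96k$, map the vertex $(\eta+X,y)$ of this cycle to $(X,y)$. Map the rest of the cycle to $(0,y)$. Map the square inside the innermost cycle to $(0,\eta-1)$.

This model sends the corner to the terminal $(0,0)$. The vertex $(\lfloor m/8\rfloor,\lfloor m/8\rfloor)$ has distance at least $62k-1\ge\eta$ from the boundary. It is therefore sent to the terminal $(0,4k+1)$.

Compose $\pi$, the random model of Lemma 6, and the model just described. The result is a random model of $C_k$ in $G$ that maps $s$ and $t$ to the two terminals. Apply Lemma 5 to it.

Only gates with $B_g\subseteq U$ and $|\pi(B_g)|\ge3$ can contribute triples. If $\pi(B_g)$ meets $r$ cells, then the expected contribution of $g$ is at most

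$$r^3(7/9)^{(r-2)/4}\le\kappa$$

for an absolute constant $\kappa$. By Theorem 7, the total length is always at least $k^3/(7K)$. There are therefore at least $k^3/(7K\kappa)$ such gates. ∎

*Proof of Theorem 1.* Apply Proposition 13 with the identity model. ∎

*Proof of Corollary 2.* Simplify the program so that no instruction denotes the empty language and every instruction contributes to the output. For each remaining language $L$, there are then strings $\alpha,\beta$ such that $\alpha L\beta$ consists of $s$–$t$ walks. All strings of $L$ therefore have the same boundary, when viewed as multisets of arcs.

A language obtained by a star contains the empty string, so all its strings have boundary zero. Each of them decomposes into directed cycles. Under a conservative weighting, the minimum weight of such a language is thus $0$.

Replace unions by minimum gates and concatenations by addition gates. Replace stars and the empty string by the constant $0$. By induction, each node computes the minimum weight of its language, so the output computes $\operatorname{dist}(s,t)$. Theorem 1 applies. ∎

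## 6 Near-Optimality on Every Minor-Free Graph

This section proves Theorem 3. Implied constants may depend on $H$, and $\operatorname{tw}$ denotes treewidth. We use three known facts.

- **(F1)** Every graph $R$ has a set of at most $\operatorname{tw}(R)+1$ vertices whose removal leaves components with at most $|V(R)|/2$ vertices each [22].
- **(F2)** An $H$-minor-free graph of treewidth $w$ has a square grid minor of side $\Omega(w)$ [4].
- **(F3)** There is a constant $c=c(H)>0$ such that every $H$-minor-free graph on $N$ vertices has at most $cN$ edges [19].

### 6.1 Disjoint Subgraphs Need Disjoint Gates

**Lemma 14.** *Under the hypotheses of Theorem 3, any nonempty vertex-disjoint subgraphs $R_1,\dots,R_q$ of $G$ satisfy*

$$\sum_i(\operatorname{tw}(R_i)+1)^3=O(n+S).$$

*Proof.* By (F2), the subgraphs without a $\Gamma_{1000}$ minor contribute $O(n)$. In each other $R_i$, choose a model of $\Gamma_{2m_i}$ with domain $U_i$, where $m_i\ge500$ and $m_i=\Omega(\operatorname{tw}(R_i))$.

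Let $Z_i$ be a path from $s$ to $U_i$ with the fewest edges, and let $\delta_i$ be its length. It ends in the fiber of some grid vertex $v_i$. This vertex is a corner of an $m_i\times m_i$ subgrid. Restrict the model to that subgrid, and add $Z_i$ to the fiber of $v_i$.

Reflect the subgrid so that $v_i=(0,0)$, and choose a target in the fiber of its center. Proposition 13 gives $\Omega(m_i^3)$ gates with

$$B_g\subseteq U_i\cup V(Z_i)\qquad\text{and}\qquad B_g\cap U_i\neq\emptyset .$$

The second condition holds because $B_g$ meets at least three fibers.

Suppose a gate is counted for both $i$ and $j\ne i$. A vertex of $B_g\cap U_i$ is not in $U_j$, so it lies on $Z_j$ before the last vertex. Hence $\delta_i<\delta_j$. By symmetry $\delta_j<\delta_i$, a contradiction. Thus $\sum_i m_i^3=O(S)$. ∎

### 6.2 The Cost of Nested Dissection

We use the version of nested dissection analyzed by Gilbert and Tarjan [9]. As in their work, the analysis relies on the sparsity of contracted graphs.

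The root *region* is $G$. In each region $R$, choose a separator $D_R$ as in (F1). The components of $R-D_R$ are the children of $R$. There are $h\le1+\log_2n$ levels, and the regions on each level are vertex-disjoint.

Eliminate all vertices except $s$, treating the separators of children before that of their parent. To eliminate $v$, perform (1) for all distinct current neighbors $u,w$ of $v$, making them adjacent. Under a conservative weighting, this preserves the distances among the remaining vertices. Afterwards, in reverse elimination order, compute

$$\operatorname{dist}(s,v)=\min_u\{\operatorname{dist}(s,u)+d[u,v]\},$$

where $u$ ranges over the neighbors of $v$ at the time of its elimination.

**Lemma 15.** *This circuit has size $O(h^2\Psi)$, where $\Psi=\sum_R|D_R|^3$.*

*Proof.* Let $N(R)$ be the set of vertices outside $R$ that have a neighbor in $R$. When $v\in D_R$ is eliminated, its neighbors lie in $D_R\cup N(R)\cup\{s\}$.

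Every vertex of $N(R)$ belongs to $D_A$ for a proper ancestor $A$ of $R$. Put $\beta_{R,A}=|N(R)\cap D_A|$. Up to a constant factor, the size of the circuit is at most

$$\sum_R|D_R|\Big(|D_R|+\sum_A\beta_{R,A}\Big)^2\le h^2\Psi+h\sum_{R,A}\beta_{R,A}^3 .$$

Here we used Cauchy–Schwarz and the inequality $xy^2\le x^3+y^3$.

It remains to show that $\sum_{R,A}\beta_{R,A}^3=O(h\Psi)$. Every separator is nonempty, so there are at most $h\Psi$ pairs $(R,A)$. Those with $\beta_{R,A}<2c$ contribute $O(h\Psi)$.

For the other pairs, fix $A$ and a level. Let $\mathcal R$ be the set of descendants $R$ of $A$ on that level with $\beta_{R,A}\ge2c$. Contract each region of $\mathcal R$, and keep only its edges to $D_A$. Applying (F3) to this minor gives

$$\sum_{R\in\mathcal R}\beta_{R,A}\le c|\mathcal R|+c|D_A|\le\frac12\sum_{R\in\mathcal R}\beta_{R,A}+c|D_A| .$$

Hence $\sum_{R\in\mathcal R}\beta_{R,A}^3\le(2c|D_A|)^3$. Summing over $A$ and the levels gives $O(h\Psi)$. ∎

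*Proof of Theorem 3.* Applying Lemma 14 to each level gives $\Psi=O(h(n+S))$. By Lemma 15, the circuit has size $O(h^3(n+S))$. ∎

## 7 Conclusion

For planar shortest paths with real weights, the $O(n^{3/2})$ cost of nested dissection is optimal among all $(\min,+)$ circuits. It is also optimal among path expression programs.

Two questions remain. The first is whether Theorem 1 holds for circuits that need only be correct on nonnegative weights, or even for monotone Boolean circuits that decide reachability. The second part of Lemma 4 fails in those settings, and a circuit might exploit the fact that crossing paths in the plane share a vertex. The second question is how far the factor $\log^3n$ in Theorem 3 can be reduced.

## A Proof of Lemma 4

By induction, each node $g$ computes a function of the form $\min_{\mu\in M_g}(\langle\mu,x\rangle+c_\mu)$ with real constants $c_\mu$.

Let the output $o$ compute $\operatorname{dist}(s,t)$, and let $x$ be conservative. Evaluate $o$ at $\lambda x$, divide by $\lambda$, and let $\lambda\to\infty$. This gives

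$$\min_{\mu\in M_o}\langle\mu,x\rangle=\operatorname{dist}_x(s,t).\tag{6}$$

For any $\varphi:V(G)\to\mathbb R$, the weighting $x_{uv}=\varphi(v)-\varphi(u)$ is conservative. By (6), every $\mu\in M_o$ satisfies

$$\langle\partial\mu,\varphi\rangle=\langle\mu,x\rangle\ge\varphi(t)-\varphi(s).$$

Since this holds for all $\varphi$, we have $\partial\mu=\mathbf 1_t-\mathbf 1_s$.

Now give weight $0$ to the arcs of a simple $s$–$t$ path $P$, and weight $1$ to all other arcs. By (6), some $\mu\in M_o$ is supported on $P$. Its boundary forces $\mu=\mathbf 1_P$.

Finally, take any node $g$ and a path from $g$ to an output $o$. At each addition gate on this path, fix a vector produced by the other input. If $\nu$ is the sum of these vectors, then $M_g+\nu\subseteq M_o$. So every $\mu\in M_g$ has boundary $\mathbf 1_t-\mathbf 1_s-\partial\nu$. ∎

## B Proof of Lemma 8

Since $\omega$ has at most two letters, different breakpoints use different offsets. Up to a term that does not depend on the offsets, $F(X)$ is a convex combination of the offsets of the breakpoints at distance less than $\ell$ from $X$. There are at most two such breakpoints.

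By (3), a fixed vertex with abscissa $X$ can lie on $Q(\omega)$ only if $F(X)$ lies in a fixed open interval of length $3$. We bound the probabilities of these interval conditions.

Some offset has coefficient at least $1/2$ in $F(X)$. Once the other offsets are fixed, at most six of its values satisfy the condition. A single condition therefore has probability at most $6/k$.

Let $X<X'$ be the abscissae of the two given vertices, so that $d=X'-X$. There are three cases.

*No breakpoint lies strictly between $X$ and $X'$.* Then $d\le\ell$. Let $\theta,\theta'$ be the offsets at the ends of the segment containing both. Up to a constant, $F(X')-F(X)$ equals $(d/\ell)(\theta'-\theta)$, and it must lie in an interval of length $6$. This leaves at most $6\ell/d+1\le7\ell/d$ values for $\theta'-\theta$. For each of them, the condition at $X$ leaves at most three values of $\theta$. The probability is at most

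$$\frac{21\ell}{dk^2}=\frac{84}{kd}.$$

*Exactly one breakpoint lies strictly between them.* Then $d\le2\ell$. By symmetry, assume that $X'$ is at distance at least $d/2$ from this breakpoint. The offset of the next breakpoint has coefficient at least $d/(2\ell)$ in $F(X')$ and does not affect $F(X)$. Given the other offsets, at most $6\ell/d+1\le8\ell/d$ of its values satisfy the condition at $X'$. The probability is at most

$$\frac6k\cdot\frac{8\ell}{dk}=\frac{192}{kd}.$$

*At least two breakpoints lie strictly between them.* The two conditions involve disjoint sets of offsets. Since $d\le23\ell=92k$, the probability is at most

$$\frac{36}{k^2}\le\frac{3312}{kd}.$$

This proves the first bound. An abscissa at distance at least $2\ell$ from both $X$ and $X'$ involves none of their offsets. Its condition is independent of the other two and contributes a further factor of at most $6/k$. ∎
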